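\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\F{{\mathcal F}}
\newcommand\bk{{\mathbf k}}
\newcommand\one{{\mathbf 1}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\bf \Large Koml\'os--Major--Tusn\'ady rates in the strong invariance principle for ergodic automorphisms of the torus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip10pt
{\it Key words}: strong approximations, optimal rates, martingales, ergodic automorphisms of the torus.

\begin{center}{\bf Abstract}\end{center}
Let $T$ be an ergodic automorphism of ${\mathbb T}^d$, hyperbolic or not. We prove that the partial sums $f\circ T+\cdots+f\circ T^n$ of a centered H\"older function satisfy the strong invariance principle with the optimal rate $O(\log n)$. Next, for any $p>2$ with conjugate exponent $q$, we obtain the rate $o(n^{1/p})$, almost surely and in ${\mathbb L}^2$, under the single condition $\sum_{|\bk|\ge b}|c_\bk|^q=O(\log^{-\theta}b)$ on the Fourier coefficients, with $\theta>q/2$. For the ${\mathbb L}^2$ statement, the threshold $q/2$ is sharp. The first result follows from a general theorem, which also gives the conjectured rate $O(\log n)$ for the doubling map.

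\section{Introduction}
Let $T$ be an ergodic automorphism of the torus ${\mathbb T}^d={\mathbb R}^d/{\mathbb Z}^d$, equipped with its Haar probability. Given a real, centered and square integrable function $f$ with Fourier coefficients $(c_\bk)_{\bk\in{\mathbb Z}^d}$, we write $S_n(f)=\sum_{i=1}^nf\circ T^i$ and $|\bk|=\max_i|k_i|$. We study the size of
\beq\label{Delta}
\Delta_n=\max_{1\le k\le n}\Big|S_k(f)-\sum_{i=1}^kZ_i\Big|\,,
\eeq
where $(Z_i)$ is a well chosen sequence of independent identically distributed (iid) Gaussian variables. For iid summands, Koml\'os, Major and Tusn\'ady \cite{KMT} and Major \cite{Ma} obtained the almost sure rate $o(n^{1/p})$ under a moment of order $p>2$, and $O(\log n)$ under an exponential moment.

For toral automorphisms, Le Borgne \cite{SLB} proved that $\Delta_n=o((n\log\log n)^{1/2})$ under a condition on the $c_\bk$. Explicit rates are due to Dedecker, Merlev\`ede and P\`ene. Let $p\in]2,4]$ and $q=p/(p-1)$. Theorem 2.2 of \cite{DMP2} gives $\Delta_n=o(n^{1/p}\log n)$ almost surely if, for every integer $b>1$,
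\beq\label{condq}
\sum_{|\bk|\ge b}|c_\bk|^q\le R\log^{-\theta}(b)
\eeq
with $\theta>1$, and if in addition
\beq\label{cond2}
\sum_{|\bk|\ge b}|c_\bk|^2\le Rb^{-\zeta}\quad\text{for some }\zeta>0\,.
\eeq
In \cite{DMP1}, condition \eqref{cond2} is relaxed to a logarithmic decay, at the price of a larger $\theta$. Both papers rest on the Skorokhod embedding, which cannot go below $n^{1/4}$ (see \cite{Ki}).

This barrier has since been crossed for processes with more structure. Berkes, Liu and Wu \cite{BLW} obtained $o(n^{1/p})$ for all $p>2$ for functions of iid sequences. Merlev\`ede and Rio \cite{MR} obtained $O(\log n)$ for bounded functions of geometrically ergodic Markov chains. For H\"older observables of systems modelled by Young towers with exponential tails, which include hyperbolic automorphisms, Korepanov \cite{Ko} proved the rate $o(n^\varepsilon)$. Cuny, Dedecker, Korepanov and Merlev\`ede \cite{CDKM} improved it to $O(\log^2n)$. They conjectured the rate $O(\log n)$, in particular for the doubling map. A non-hyperbolic automorphism has no Markov partition, and as far as we know no rate below $n^{1/4}$ was available in that case.

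In Theorem \ref{holder} we obtain $O(\log n)$ for every ergodic automorphism and every H\"older function. In Theorem \ref{fourier} we improve the main theorem of \cite{DMP2} in four ways: every $p>2$ is allowed, the factor $\log n$ disappears, condition \eqref{cond2} is dropped, and $\theta>1$ is weakened to $\theta>q/2$.

\section{Strong invariance principles for ergodic automorphisms of the torus}
The map $T$ is induced by an integer matrix $A$ with determinant $\pm1$, none of whose eigenvalues is a root of unity. Eigenvalues of modulus one are allowed, with or without Jordan blocks. For the functions considered in the two theorems below, Theorem 2.1 of \cite{DMP2} shows that
$$\sigma^2=\sum_{k\in\mathbb Z}\E(f\cdot f\circ T^k)=\lim_{n\to\infty}n^{-1}\E(S_n(f)^2)$$
is well defined.

\begin{Theorem}\label{holder}
Let $T$ be an ergodic automorphism of ${\mathbb T}^d$ and let $f$ be a centered H\"older continuous function. On an enlargement of ${\mathbb T}^d$, there are iid ${\mathcal N}(0,\sigma^2)$ variables $Z_i$ such that
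$$\Delta_n=O(\log n)\quad\text{almost surely.}$$
If $\sigma>0$, no choice of the $Z_i$ gives $o(\log n)$.
\end{Theorem}

The next result allows unbounded functions.

\begin{Theorem}\label{fourier}
Let $T$ be an ergodic automorphism of ${\mathbb T}^d$, let $p\in]2,\infty[$ and $q=p/(p-1)$. Let $f$ be a centered function satisfying \eqref{condq} for some $\theta>q/2$. On an enlargement of ${\mathbb T}^d$, there are iid ${\mathcal N}(0,\sigma^2)$ variables $Z_i$ such that
$$\Delta_n=o(n^{1/p})\quad\text{almost surely and in }{\mathbb L}^2.$$
\end{Theorem}

Since $q/2<1$, this contains Theorem 2.1 of \cite{DMP1} and Theorem 2.2 of \cite{DMP2}. It applies for instance if $|c_\bk|^q\le C\prod_{i=1}^d(1+|k_i|)^{-1}\log^{-1-\alpha}(2+|k_i|)$ with $\alpha>q/2$. We now discuss the exponent $\theta$.

\begin{Proposition}\label{sharp}
Let $T$, $p$ and $q$ be as in Theorem \ref{fourier}.
\begin{itemize}
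\item[1.] There is a centered $f$ satisfying \eqref{condq} with $\theta=q/2$ for which no choice of the $Z_i$ gives $\|\Delta_n\|_2=o(n^{1/p})$.
\item[2.] There is a centered $f$ satisfying \eqref{condq} with $\theta=\theta_*:=\frac{p^2+4}{2(p-1)(p+2)}$ for which no choice of the $Z_i$ gives $\Delta_n=o(n^{1/p})$ almost surely.
\end{itemize}
\end{Proposition}

Thus Theorem \ref{fourier} is sharp as stated. If only the almost sure conclusion is required, we do not determine the critical exponent. It lies in $[\theta_*,q/2]$, which is $[5/9,2/3]$ for $p=4$.

\medskip

The proofs use neither a Markov partition nor the Skorokhod embedding. We replace the summands one at a time, from the last to the first. Those already replaced provide Gaussian noise, as in Lindeberg's method for martingales (see Bolthausen \cite{Bo}). This noise absorbs the current summand, at the cost of a small change of density. We then remove the density by moving Brownian bridges at dyadic scales. The dyadic scheme is in the spirit of \cite{KMT}, and each bridge is moved by the Ornstein--Uhlenbeck flow, as in Otto and Villani \cite{OV}. This part of the argument applies to general stationary sequences and is given in the Appendix.

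\section{Proofs of Theorems \ref{holder} and \ref{fourier} and of Proposition \ref{sharp}}
We write $a\ll b$ for $a\le Cb$. Let $E^u$ be the unstable subspace of $A$, and let $E^{cs}$ be its invariant complement. Let $B$ be the transpose of $A$ and $e_\bk(x)=e^{2i\pi\langle\bk,x\rangle}$, so that $e_\bk\circ T=e_{B\bk}$. Denote by $u(\bk)$ the distance from $\bk$ to $(E^u)^\perp$. By ergodicity and Kronecker's theorem, $(E^u)^\perp$ contains no nonzero integer point. Katznelson's lemma \cite[Lemma 3]{Ka} then gives $u(\bk)\gg|\bk|^{-d}$. Hence there is $\lambda>1$ such that, for $j\ge0$ and $\bk\in{\mathbb Z}^d\setminus\{0\}$,
\beq\label{kat}
\|A^{-j}|_{E^u}\|\ll\lambda^{-j},\qquad u(B^j\bk)\gg\lambda^ju(\bk),\qquad|\bk|^{-d}\ll u(\bk)\ll|\bk|\,.
\eeq

We use a randomized version of the filtration of \cite{Lind,SLB}. Let $y$ be uniform on ${\mathbb T}^d$. Let $(\omega_j)_{j\in\mathbb Z}$ be iid, independent of $y$, and uniform on a cube of $E^u$ centered at $0$. Functions on ${\mathbb T}^d$ are viewed as functions of $y$, and $T$ extends to $\tau(y,(\omega_j))=(Ty,(\omega_{j+1}))$. Set
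$$\xi_j=\sum_{i\ge1}A^{-i}\omega_{j+i},\qquad x_j=T^jy-\xi_j,\qquad\F_j=\sigma(x_j,(\omega_i)_{i\le j})\,.$$
Each $x_j$ is uniform and independent of $(\omega_i)_{i\in\mathbb Z}$, and $x_j=Tx_{j-1}+\omega_j$. Therefore $\F_j=\tau^{-j}\F_0$ is increasing, and $(\omega_i)_{i>j}$ is independent of $\F_j$. We write $\E_j=\E(\cdot|\F_j)$ and $P_j=\E_j-\E_{j-1}$.

Note that $|\E(e_\bk(\omega_0))|\ll1/u(\bk)$. Since $x_i=T^ix_0+\sum_{l=1}^iA^{i-l}\omega_l$, integrating with respect to $\omega_1$ and using \eqref{kat} gives, for $\bk\ne0$, $i\ge0$ and $h$ bounded,
\beq\label{decay}
\|\E_0(e_\bk(x_i)h(\omega_i))\|_\infty\ll\|h\|_\infty\lambda^{-i}|\bk|^d\,.
\eeq
(The cases $i\le1$ are trivial.) In particular, any centered $f$ in ${\mathbb L}^2$ satisfies $\E_{-\infty}(f)=0$. It also satisfies $\E_\infty(f)=f$, because $y=x_0+\xi_0$.

\subsection{Proof of Theorem \ref{holder}}
We apply Theorem \ref{KMTgene} of the Appendix, after Sinai's reduction \cite{Si} to an adapted sequence. Let
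\begin{align*}
g(x,\omega)&=f(x)+\sum_{l\ge1}\big(f(T^{-l}x)-f(T^{-l}(x-\omega))\big),\\
\chi_k&=\sum_{l\ge0}\big(f(T^{k-l}y)-f(T^{-l}x_k)\big)\,.
\end{align*}
By \eqref{kat}, the terms of both series decay exponentially and uniformly. In the first series, their H\"older constants grow at most exponentially. Hence $\chi_k$ is bounded and $g$ is $\alpha$-H\"older for some $\alpha\in]0,1[$. With $X_k=g(x_k,\omega_k)$ we have $f(T^ky)=X_k+\chi_k-\chi_{k-1}$. It remains to check \eqref{H} for $(X_k)$.

Let $1\le k_1\le\dots\le k_j$ with $j\le3$, and let $G(x)$ be the expectation of $X_{k_1}\cdots X_{k_j}$ for the chain started from $x_{k_1-1}=x$. Start a second chain from $x+h$, and write $Ah=h^u+h^{cs}$ in $E^u\oplus E^{cs}$. Outside an event of probability $O(|h|)$, we can drive it with $\omega_{k_1}-h^u$ in place of $\omega_{k_1}$, and with the same later innovations. The two chains then differ at time $k$ by $A^{k-k_1}h^{cs}=O(k_j^d|h|)$. Therefore $|G(x+h)-G(x)|\ll k_j^d|h|^\alpha$.

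Approximating $G$ by its Fej\'er mean of degree $b$ and using \eqref{decay}, we get
$$\|\E_0(G(x_{k_1-1}))-\E(G(x_0))\|_\infty\ll k_j^db^{-\alpha}+b^{2d}\lambda^{-k_1}\,.$$
The choice $b=[\lambda^{k_1/(4d)}]$ gives \eqref{H}.

The last assertion is the classical Erd\H os--R\'enyi obstruction. Cut $[1,n]$ into blocks of length $[\epsilon\log n]$. The largest block sum of the $Z_i$ is equivalent in probability to $\sigma\sqrt{2\epsilon}\log n$. Those of $f$ are at most $\epsilon\|f\|_\infty\log n$, which is smaller by a multiple of $\log n$ when $\epsilon$ is small. $\square$

\subsection{Proof of Theorem \ref{fourier}}
Choose $\varepsilon\in]0,1/p[$ such that $\beta:=1/2+2\varepsilon<\theta/q$. For $r\in[2,\infty]$ with conjugate exponent $r'$, and for a real centered function $g$ with Fourier coefficients $\hat g(\bk)$, let
$$\|g\|_{r,b}=\Big(\sum_\bk\big(|\hat g(\bk)|\log^b(2+|\bk|)\big)^{r'}\Big)^{1/r'}\,.$$
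By \eqref{condq}, $\|f\|_{p,\beta}<\infty$. We normalize $f$ so that $\|f\|_{p,\beta}\le1$.

A direct computation gives $P_0(e_\bk)=e_\bk(x_0)\pi_\bk(\omega_0)$, where
$$\pi_\bk(\omega)=\E(e_\bk(\xi_0))\big(1-e_\bk(-\omega)\E(e_\bk(\omega_0))\big)\,.$$
Thus $|\pi_\bk|\ll\min(u(\bk),1/u(\bk))$. By \eqref{kat}, the numbers $\mu_j(\bk)=\|\pi_{B^j\bk}\|_\infty$ satisfy
\beq\label{mu}
\sum_{j\in\mathbb Z}\mu_j(\bk)\ll1\qquad\text{and}\qquad\mu_j(\bk)\ll|\bk|^d\lambda^{-|j|}\,.
\eeq
Consequently $\sum_j((1+|j|)^b\mu_j(\bk))^{r'}\ll\log^{br'}(2+|\bk|)$. The Hausdorff--Young inequality, applied conditionally on $\omega_0$, gives
$$\|P_0(g\circ T^j)\|_r^{r'}\le\sum_\bk|\hat g(\bk)|^{r'}\mu_j(\bk)^{r'}\,.$$
By H\"older's inequality in $j$, it follows that
\beq\label{proj}
\sum_{j\in\mathbb Z}(1+|j|)^{b'}\|P_0(g\circ T^j)\|_r\ll\|g\|_{r,b}\qquad\text{if }0\le b'<b-1/r\,.
\eeq
We can therefore define the martingale differences $d_i(g)=\sum_jP_i(g\circ T^j)$, and
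$$M_n(g)=\sum_{i=1}^nd_i(g),\qquad\sigma(g)=\|d_0(g)\|_2,\qquad\delta_N(g)=\big(\E_0(M_N(g)^2)\big)^{1/2}-\sigma(g)\sqrt N\,.$$
We need three lemmas. The word \emph{approximation} in the third one is defined at the beginning of the Appendix.

\begin{Lemma}\label{L1}
$\max_{k\le n}|S_k(f)-M_k(f)|=o(n^{1/p})$ almost surely and in ${\mathbb L}^2$. In particular $\sigma(f)=\sigma$.
\end{Lemma}

\begin{Lemma}\label{L2}
Uniformly in $N$ and $g$, $\|\delta_N(g)\|_p\ll N^{1/p-\varepsilon}\|g\|_{p,\beta}$ and $\|\delta_N(g)\|_\infty\ll\|g\|_{\infty,\beta}$.
\end{Lemma}

\begin{Lemma}\label{L3}
Assume that $\sigma>0$. For each $J$, there is an approximation $(W_k)_{k\le2^J}$ by a standard Gaussian random walk such that $2^{-J/p}\max_{k\le2^J}|M_k(f)-\sigma W_k|\le\Xi_J+\Xi'_J$, where $\sum_J(\|\Xi_J\|_r^r+\|\Xi'_J\|_2^2)<\infty$ for some $r>2$.
\end{Lemma}

If $\sigma=0$, then $M_n(f)=0$ and Lemma \ref{L1} suffices. Otherwise, we shift the approximations of Lemma \ref{L3} to the intervals $]2^J,2^{J+1}]$ and concatenate them. Since $\Xi_J+\Xi'_J$ tends to $0$ almost surely and in ${\mathbb L}^2$, Theorem \ref{fourier} follows.

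\medskip

\noindent{\bf Proof of Lemma \ref{L1}.} Let $R_n=S_n(f)-M_n(f)$. By Proposition 4.1 of \cite{DMP2} and \eqref{proj} with $b'=1/2+\varepsilon-1/p$,
$$\|R_n\|_p^2\ll\sum_{m=1}^n\Big(\sum_{|j|\ge m}\|P_0(f\circ T^j)\|_p\Big)^2\ll n^{2/p-2\varepsilon}\,.$$
As in \cite{W}, a dyadic decomposition gives $2^{-J/p}\max_{k\le2^J}|R_k|\le\sum_{j\le J}Y_{j,J}$, where
$$Y_{j,J}=2^{-J/p}\max_{0\le i<2^{J-j}}|R_{2^j}|\circ\tau^{i2^j}\,.$$
For fixed $j$, $Y_{j,J}\to0$ almost surely by the Borel--Cantelli lemma. Moreover
$$\PP\big(\sup_{J\ge j}Y_{j,J}>x\big)\le\sum_{i\ge1}\PP(|R_{2^j}|^p>i2^jx^p)\ll2^{-jp\varepsilon}x^{-p}\,,$$
so that $\|\sup_JY_{j,J}\|_2\ll2^{-j\varepsilon}$. We conclude by dominated convergence. $\square$

\medskip

\noindent{\bf Proof of Lemma \ref{L2}.} Let $r\in\{p,\infty\}$ and $\|g\|_{r,\beta}\le1$. For $m\ge1$, let $g_m$ be the Fourier sum of $g$ over $|\bk|\le e^m$. Then
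$$d_i(g_m)=\sum_{|\bk|\le e^m}\sum_{j\in\mathbb Z}\hat g(\bk)e_{B^j\bk}(x_i)\pi_{B^j\bk}(\omega_i)\,.$$
Expand the square of this sum, for $i\ge1$. The terms with $B^j\bk+B^{j'}\bk'=0$ are independent of $\F_0$. The others are centered. By \eqref{decay}, their conditional expectations given $\F_0$ are
$$\ll\mu_j(\bk)\mu_{j'}(\bk')\min\big(1,\lambda^{-i}e^{dm}\Lambda^{|j|+|j'|}\big)\,,$$
where $\Lambda$ depends only on $A$. Bound $\min(1,x)$ by $x^s$, where $s\in]0,1]$ satisfies $\Lambda^s<\lambda$, and use \eqref{mu}. We get $\|\E_0(d_i(g_m)^2)-\sigma(g_m)^2\|_\infty\ll e^{Cm}\lambda^{-si}$.

Hence there is an integer $C_0$ such that, for $N\ge C_0m$,
$$\E_0(M_N(g_m)^2)=\E_0(M_{C_0m}(g_m)^2)+(N-C_0m)\sigma(g_m)^2+O(e^{-2m})\,.$$
Since $|\sqrt{x+z}-\sqrt{x'+z}|\le|\sqrt x-\sqrt{x'}|$ for $x,x',z\ge0$, this implies
$$|\delta_N(g_m)|\le|\delta_{C_0m}(g_m)|+O(e^{-m})\,.$$
On the other hand, the triangle inequality and \eqref{proj} with $b=1/r+\varepsilon$ give, for any $N$,
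$$\|\delta_N(g)-\delta_N(g_m)\|_r\le2\sqrt N\,\|d_0(g-g_m)\|_r\ll\sqrt N\,m^{1/r-1/2-\varepsilon}\,.$$
Therefore $\|\delta_N(g)\|_r\le\|\delta_{C_0m}(g)\|_r+O(m^{1/r-\varepsilon})$ whenever $C_0m\le N\le2C_0m$. We iterate this along $m=1,2,4,\dots$, starting from $\|\delta_N(g)\|_r\ll1$ for $N\le C_0$. $\square$

\medskip

\noindent{\bf Proof of Lemma \ref{L3}.} We may assume that $J$ is large. We sort the Fourier coefficients by size. Let $b_\bk=|c_\bk|\log^\beta(2+|\bk|)$. For $s\ge0$, let $h_s$ be the Fourier sum of $f$ over the $\bk$ such that $2^{-s-1}<b_\bk^q\le2^{-s}$, and let $w_s$ be the sum of the corresponding $b_\bk^q$. Then $\sum_sw_s\le1$ and
\beq\label{pieces}
\|h_s\|_{\infty,\beta}\ll2^{s/p},\qquad\sigma(h_s)^2\ll\|h_s\|_{2,\beta}^2\le2^{-s(1-2/p)}w_s\,.
\eeq
Fix an even integer $r>p$, and set
$$\eta=\min\Big(\frac{\varepsilon p}{3r},\frac14-\frac1{2p}\Big),\qquad\kappa=\frac\eta2\Big(\frac1p-\frac1r\Big)\,.$$
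Let $n=2^J$, $I=[(1-\eta)J]$, $N=2^I$ and $K=n/N$. Define $f'=\sum_{s<I}h_s$ and $g=\sum_{s<J}h_s$. Both $\sigma(f')$ and $\sigma(g)$ tend to $\sigma$ as $J\to\infty$.

\emph{Approximation up to time $N$.} Let $r_1>r$ be a large even integer. By \eqref{proj}, \eqref{pieces} and Lemma \ref{L2}, Theorem \ref{bounded} applies to $M(f')/\sigma(f')$ with $\alpha\ll N^{1/p}$. It gives an approximation $W$ such that
$$\big\|\max_{k\le N}|M_k(f')-\sigma(f')W_k|\big\|_{r_1}\ll N^{1/p+\kappa}\,.$$
We use the same $W$ for $g$, and put ${\mathcal E}=\max_{k\le N}|M_k(g)-\sigma(g)W_k|$. Note that $|\sigma(g)-\sigma(f')|\sqrt N\ll N^{1/p}$ by \eqref{pieces}.

For $s\ge I$, both $|d_0(h_s)|$ and $(\E_0(M_N(h_s)^2))^{1/2}$ are $O(2^{s/p})$, again by \eqref{proj}, \eqref{pieces} and Lemma \ref{L2}. So Lemma \ref{energy} gives, for even $l$,
$$\E\big(\max_{k\le N}|M_k(h_s)|^l\big)\ll N2^{s(l/p-1)}w_s\,.$$
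Summing the norms over $I\le s<J$, we obtain $\|{\mathcal E}\|_{r_1}\ll n^{1/p}$ and
$$K^{1/r}\|{\mathcal E}\|_r\ll n^{1/p}(n^{-\kappa}+v_J),\qquad v_J=\sum_{s<J}2^{-(J-s)(1/p-1/r)}w_s^{1/r}\,.$$
By Young's inequality, $\sum_Jv_J^r<\infty$.

\emph{Approximation up to time $n$.} We apply Proposition \ref{step} to $M(g)/\sigma(g)$, with $a=n^{-\kappa}$ and $L$ a large constant. Since $a\sqrt N\gg n^{1/p+\kappa}$, the truncated term in \eqref{stepineq} is $O(1)$ if $r_1$ is large enough. The exponential term is also $O(1)$. By Lemma \ref{L2},
$$\|\delta_N(g)\|_r\le\|\delta_N(g)\|_p^{p/r}\|\delta_N(g)\|_\infty^{1-p/r}\ll n^{1/p-3\eta}\,.$$
As $K^2\ll n^{2\eta}$, we get an approximation $(W_k)_{k\le n}$ for which $\Xi_J=n^{-1/p}\max_{k\le n}|M_k(g)-\sigma(g)W_k|$ satisfies $\|\Xi_J\|_r\ll n^{-\kappa}+v_J$.

Finally, let $\Xi'_J=n^{-1/p}\max_{k\le n}(|M_k(f-g)|+\sigma(f-g)|W_k|)$. By Doob's inequality, \eqref{proj} and \eqref{pieces},
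$$\|\Xi'_J\|_2^2\ll n^{1-2/p}\|f-g\|_{2,\beta}^2\ll\sum_{s\ge J}2^{-(s-J)(1-2/p)}w_s\,,$$
which is summable in $J$. $\square$

\subsection{Proof of Proposition \ref{sharp}}
Let $\phi(x)=\sqrt2\cos(2\pi x_1)$, where $x_1$ is the first coordinate of $x$. The functions $\phi\circ T^j$ are orthonormal. For $\gamma\in]0,1/2[$, let $a_j=j^{-1-\gamma}$ and $f=\sum_{j\ge1}a_j\phi\circ T^j$. The frequencies of $\phi\circ T^j$ grow at most exponentially in $j$, so \eqref{condq} holds with $\theta=q(\gamma+1/p)$.

The covariances $\E(f\cdot f\circ T^l)$ are at least $a_{|l|+1}$, and their sum is $\sigma^2=(\sum a_j)^2$. Hence $\sigma^2m-\|S_m(f)\|_2^2\gg m^{1-\gamma}$, and
\beq\label{gap}
\sigma\sqrt m-\|S_m(f)\|_2\gg m^{1/2-\gamma}\,.
\eeq
Item 1 follows by taking $\gamma=1/2-1/p$.

For Item 2, take $\gamma=(p-2)/(2p+4)$, so that $\theta=\theta_*$. Theorem \ref{holder} applied to $\phi$ gives iid standard Gaussian variables $Z'_i$ such that, almost surely,
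$$S_n(f)=\sum_{i\le n}Y_i+O(\log n),\qquad Y_i=\sum_ja_jZ'_{i+j}\,.$$
Suppose that $\Delta_n=o(n^{1/p})$ almost surely, and glue the two enlargements together.

Let $m=[\epsilon n^{1/2+1/p}]$ and $D=[n/m]$. Consider the first $D$ block sums of length $m$, for $(Y_i)$ and for $(Z_i)$. Their two quadratic means differ by $o(n^{1/p})$. Each family of block sums is a Gaussian vector whose covariance matrix has norm at most $\sigma^2m$. So the mean of the squares has variance at most $2\sigma^4m^2/D$. With probability at least $1/2$, the two quadratic means are therefore within $C\sqrt{m/D}\ll\epsilon n^{1/p}$ of $\|S_m(f)\|_2$ and $\sigma\sqrt m$ respectively. By \eqref{gap}, these two numbers differ by at least a multiple of $\epsilon^{1/2-\gamma}n^{1/p}$. This is a contradiction for small $\epsilon$. $\square$

\section{Appendix}
Let $\tau$ be an invertible measure preserving map of a probability space, and let $\F_i=\tau^{-i}\F_0$ be an increasing filtration. We write $\E_i=\E(\cdot|\F_i)$.

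By an \emph{approximation} up to time $N$ we mean a random vector with a prescribed law, independent of $\F_0$, and measurable with respect to $\F_N$ and one extra uniform variable. To approximate an adapted vector, it suffices to couple its conditional law given $\F_0$ with the prescribed law. The couplings below are explicit, so they depend measurably on the conditioning.

Suppose that approximations are shifted to consecutive time intervals and built with independent uniform variables. Then each one is independent of all that precedes its interval, so they can be concatenated. Successive couplings are always glued into a Markov chain.

We start with two tools.

\begin{Lemma}\label{OU}
Let $\Pi$ be a centered Gaussian law on a finite dimensional space, whose coordinates have variance at most $t$. Let $|\chi|\le1/2$ and $\int\chi\,d\Pi=0$. There is a coupling $(V,V')$ of $(1+\chi)\Pi$ and $\Pi$ such that
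$$\big\||V-V'|_\infty\big\|_r\le4\sqrt t\,\|\chi\|_{{\mathbb L}^r(\Pi)}\quad\text{for all }r\ge2\,.$$
If $\chi$ is $\Lambda$-Lipschitz for the norm $|\cdot|_\infty$, then also $|V-V'|_\infty\le2t\Lambda$.
\end{Lemma}

\noindent{\bf Proof.} The law $\Pi$ is the image of a standard Gaussian law $\gamma$ under a linear map, whose norm from the Euclidean norm to $|\cdot|_\infty$ is at most $\sqrt t$. So it suffices to treat $\gamma$, with $t=1$ and the Euclidean norm.

Let $Q_s$ be the Ornstein--Uhlenbeck semigroup. The laws $(1+Q_s\chi)\gamma$ are transported by the flow of $-\nabla Q_s\chi/(1+Q_s\chi)$, which is smooth and globally Lipschitz for $s>0$. Mehler's formula gives
$$|\nabla Q_s\chi|\le(e^{2s}-1)^{-1/2}(Q_s\chi^2)^{1/2}\qquad\text{and}\qquad|\nabla Q_s\chi|\le e^{-s}\,{\rm Lip}(\chi)\,.$$
Since $\int_0^\infty(e^{2s}-1)^{-1/2}ds=\pi/2$, the trajectories have limits at $s=0$ and $s=\infty$. These limits have laws $(1+\chi)\gamma$ and $\gamma$. Both bounds follow by integrating the speed, using $1/2\le1+Q_s\chi\le3/2$. $\square$

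\begin{Lemma}\label{energy}
Let $d_i=d_0\circ\tau^i$ be martingale differences with partial sums $M_k$. If $|d_0|\le\alpha$ and $\E_0(M_N^2)\le\alpha^2$, then $\E(\max_{k\le N}|M_k|^r)\le C_r\alpha^{r-2}\E(M_N^2)$ for every even integer $r\ge2$.
\end{Lemma}

\noindent{\bf Proof.} This is the classical energy inequality. For $1\le k\le N$ we have $\E_k(\sum_{i=k}^Nd_i^2)\le2\alpha^2$. Successive conditionings give $\E((\sum_{i\le N}d_i^2)^j)\le j!(2\alpha^2)^{j-1}\E(M_N^2)$. We conclude by Burkholder's inequality. $\square$

\subsection{The logarithmic rate for bounded sequences}

\begin{Theorem}\label{KMTgene}
Let $X_0$ be bounded, centered and $\F_0$-measurable, and let $X_i=X_0\circ\tau^i$ and $S_n=X_1+\dots+X_n$. Assume that there are $C>0$ and $\rho\in]0,1[$ such that, for $j\le3$ and $1\le k_1\le\dots\le k_j$,
\beq\label{H}
\|\E_0(X_{k_1}\cdots X_{k_j})-\E(X_{k_1}\cdots X_{k_j})\|_\infty\le Ck_j^C\rho^{k_1}\,.
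\eeq
Let $\sigma^2=\sum_{k\in\mathbb Z}\E(X_0X_k)$. On an enlarged space, there are iid ${\mathcal N}(0,\sigma^2)$ variables $Z_i$ such that $S_n-\sum_{i\le n}Z_i=O(\log n)$ almost surely.
\end{Theorem}

\noindent{\bf Proof.} Since $\sum_{k\ge1}\|\E_0(X_k)\|_\infty<\infty$, the sum $S_n$ differs by a bounded term from a martingale with variance $n\sigma^2$. This settles the case $\sigma=0$. Otherwise we normalize so that $\sigma^2=2$, and put $H=\|X_0\|_\infty$.

\medskip

\emph{Step 1. An iid sequence with the same first three cumulants.} Let $j\le3$ and $1\le k_1\le\dots\le k_j=m$. By \eqref{H}, the joint cumulant of $X_{k_1},\dots,X_{k_j}$ and its conditional version given $\F_0$ differ by $O(m^C\rho^{k_1})$. Both are also $O(m^C\rho^g)$, where $g$ is any gap $k_{l+1}-k_l$. Indeed, by \eqref{H}, moments factorize across the gap up to this error. Either $k_1$ or some gap is at least $m/3$, so the difference is always $O(m^C\rho^{m/3})$. By stationarity, the unconditional cumulants decay exponentially in $k_j-k_1$.

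Now sum over the tuples whose maximum is $m$. We find that the $j$-th conditional cumulant of $S_m$, minus that of $S_{m-1}$, converges uniformly and exponentially fast to a constant $\kappa_j$. Here $\kappa_1=0$ and $\kappa_2=2$.

Let $U=G+Y$ be independent of everything else, with $G$ and $Y$ independent. We take $G$ standard Gaussian, and $Y$ two-valued and centered, with variance $1$ and third moment $\kappa_3$. Passing from cumulants to moments, we get $\rho_1<1$ such that
\beq\label{match}
\|\E_0(S_m^j)-\E_0((S_{m-1}+U)^j)\|_\infty\ll\rho_1^m\qquad(j\le3,\ m\ge1)\,.
\eeq
We shall construct, for each $n$, an approximation $(U_1,\dots,U_n)$ by iid copies $U_i=G_i+Y_i$ of $U$ such that
\beq\label{finite}
\PP\Big(\max_{k\le n}\Big|\sum_{i\le k}(X_i-U_i)\Big|>C\log n\Big)\ll n^{-2}\,.
\eeq
Concatenating these on intervals of lengths $2^{2^l}$ gives $S_n-\sum_{i\le n}U_i=O(\log n)$ almost surely. The theorem then follows from the result of \cite{KMT} for iid variables with an exponential moment.

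\medskip

\emph{Step 2. Reduction to the replacement of one summand.} From now on we work under the conditional law given $\F_0$, and $\E_k$ denotes conditioning on $X_1,\dots,X_k$. The shifted versions of \eqref{match} remain true.

Choose an integer $h$ with $\rho_1^h\le1/4$, and $\nu>0$ with $e^{2\nu Hh}\le\sqrt2$. For $n$ large and a large constant $K$, set
$$L_j=2^j\lceil K\log n\rceil,\qquad m_j=1+hj,\qquad a_j=10\sqrt{L_j\log n},\qquad t_j=a_j/L_j\,,$$
and $J=\lceil10\log n\rceil$. Thus $t_j=2^{-j/2}t_0$, and $t_0\le10/\sqrt K$ is as small as we wish.

Say that a law on paths is \emph{linked} to another, with weights $c_k\ge0$ and defect $\epsilon$, if there are a coupling $(V,V')$ and an event $\Gamma$ such that $\PP(\Gamma^c)\le\epsilon$ and
$$\E\big(e^{\nu|V_k-V'_k|}\one_\Gamma\,\big|\,V\big)\le e^{c_k}\quad\text{for all }k\,.$$
When links are glued into a Markov chain, their weights add up, and so do their defects. Two laws at total variation distance $\epsilon$ are linked with zero weights and defect $\epsilon$.

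Let $\mu_i$ be the law of the partial sums of $(X_1,\dots,X_i,U_{i+1},U_{i+2},\dots)$. We claim that, for $m_J<i\le n$, $\mu_i$ is linked to $\mu_{i-1}$ with defect $O(n^{-9})$ and weights
\beq\label{weights}
c_k\ll\sum_{j=0}^{J-1}(1+j)^42^{-3j/2}\,\one_{i-m_{j+1}\le k\le i+L_{j+1}}\,.
\eeq
For each $k$, the sum over $i$ of these weights is $O(L_0)$. So the claim gives a coupling of $\mu_n$ and $\mu_{m_J}$ such that
$$\PP\big(\max_{k\le n}|V_k-V'_k|>x\big)\ll n^{-8}+ne^{CL_0-\nu x}\,.$$
Replacing the first $m_J=O(\log n)$ summands by independent copies of $U$ then yields \eqref{finite}.

\medskip

\emph{Step 3. Absorbing the summand.} Fix $i$. The variables $Y_k$ with $k>i$ are the same on both sides and independent of the rest, so we omit them. Let $W(t)=G_{i+1}+\dots+G_{i+t}$, and let $\Pi$ be the law of $((X_k)_{k<i},W)$. Such a pair describes the path which equals $S_k$ at times $k<i$, and $S_{i-1}+W(t)$ at time $i+t$.

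Let $Q$ and $Q'$ be the laws obtained by adding $X_i\min(t/L_0,1)$ and $U\min(t/L_0,1)$ respectively to $W(t)$. Put
$$g_j(x,z)=\exp\big(xz/L_j-z^2/(2L_j)\big)\,.$$
The density of $Q'$ with respect to $\Pi$ is $\E(g_0(x,U))$, evaluated at $x=W(L_0)$. By Jensen's inequality, it is at least $e^{-1/L_0}\ge1/2$.

The law $\mu_i$ is linked to $Q$ by a displacement of at most $H$ on $[i,i+L_0]$. The law $Q'$ is linked to $\mu_{i-1}$ by a displacement of at most $|U|$ on the same interval. Given a path of law $Q'$ with $|W(L_0)|\le a_0$, the conditional law of $U$ has density at most $2e^{t_0|U|}$ with respect to its unconditional law. Hence both links have bounded weights, supported by $[i,i+L_0]$, and defect $O(n^{-10})$. It remains to link $Q$ to $Q'$.

Write $Q-Q'=\psi\Pi$. Let $\Sigma_j=\sum_{i-m_j<k<i}X_k$ and $\Theta_j=\Sigma_j+W(L_j)$. Let ${\mathcal G}_j$ be generated by $(X_k)_{k\le i-m_j}$, by $\Theta_j$, and by the increments of $W$ after $L_j$. These $\sigma$-fields decrease, and $\psi$ is ${\mathcal G}_0$-measurable. Comparing the conditional densities of $\Theta_j$ under $Q$, $Q'$ and $\Pi$, we get $\psi_j:=\E_\Pi(\psi|{\mathcal G}_j)=\Psi_j(\Theta_j)$, where
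$$\Psi_j(x)=\frac{\E_{i-m_j}\big(g_j(x,\Sigma_j+X_i)-g_j(x,\Sigma_j+U)\big)}{\E_{i-m_j}\big(g_j(x,\Sigma_j)\big)}\,.$$

Let $x$ be complex with $|x|\le2a_j$. The Taylor series of $g_j(x,\cdot)$ is dominated by that of $\exp(2t_jz+t_j^2z^2/2)$. Moreover $|\Sigma_j|\le Hm_j$ and $t_jm_j\ll t_0$. So for $K$ large, the denominator has modulus at least $1/2$. In the numerator we expand to order three and use \eqref{match}. This gives
$$|\Psi_j(x)|\ll t_j\rho_1^{m_j}+(t_jm_j)^4,\qquad\text{hence}\qquad|\Psi_j(x)|\le\eta_j:=Ct_0(1+j)^44^{-j}\,,$$
with $C$ independent of $K$. We choose $K$ so large that $\sup_j\eta_j\le1/20$. By Cauchy's estimate, $|\Psi'_j|\le\eta_j/a_j$ on $[-a_j,a_j]$.

Define $\tilde\psi_j$ by evaluating $\Psi_j$ at the point of $[-a_j,a_j]$ nearest to $\Theta_j$, and then subtracting the mean under $\Pi$. Then $|\tilde\psi_j|\le2\eta_j$, and $\tilde\psi_j$ is $(\eta_j/a_j)$-Lipschitz in $W(L_j)$. For $K$ large, the Gaussian tail bound gives
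\beq\label{L1err}
\|\tilde\psi_j-\psi_j\|_{{\mathbb L}^1(\Pi)}\ll(Q+Q'+\Pi)(|\Theta_j|>a_j)\ll n^{-10}\,.
\eeq

\medskip

\emph{Step 4. Removing the density.} The measure $Q'-\Pi/2$ is nonnegative, and $Q=(Q'-\Pi/2)+(1+2\psi_0)\Pi/2$. We leave the first part in place. By \eqref{L1err}, and since $|\tilde\psi_J|\ll n^{-10}$, it suffices to link $(1+2\tilde\psi_j)\Pi$ to $(1+2\tilde\psi_{j+1})\Pi$ for each $j<J$. We do this in three moves.

First, condition on $(X_k)_{k<i}$ and on $(W(t))_{t\ge L_{j+1}}$. Let $\psi'_j$ be the corresponding conditional expectation of $\tilde\psi_j$ under $\Pi$. What remains random is a Gaussian bridge on $[0,L_{j+1}]$. By the Lipschitz bound of Lemma \ref{OU}, we pass to $(1+2\psi'_j)\Pi$ by moving the path on $[i,i+L_{j+1}]$ only, by at most
$$CL_{j+1}\eta_j/a_j\ll(1+j)^42^{-3j/2}\,.$$

Next, let $\psi''_j=\E_\Pi(\tilde\psi_j|{\mathcal G}_{j+1})$, and condition on ${\mathcal G}_{j+1}$. Under both $(1+2\psi'_j)\Pi$ and $(1+2\psi''_j)\Pi$, the bridge $(W(t)-tW(L_{j+1})/L_{j+1})_{t\le L_{j+1}}$ has the same law, and it is independent of $(X_k)_{i-m_{j+1}<k<i}$. The two conditional laws of this last vector have a density ratio $1+O(\eta_j)$. We keep the bridge and use a maximal coupling for the vector. Given the current path, a change occurs with probability $O(\eta_j)$. Since $\Theta_{j+1}$ is preserved, a change moves the path on $[i-m_{j+1},i+L_{j+1}]$ only, by at most $2Hm_{j+1}$. The weight is therefore
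$$\ll\eta_je^{2\nu Hm_{j+1}}\ll(1+j)^42^{-3j/2}\,.$$

Finally, $\|\psi''_j-\tilde\psi_{j+1}\|_{{\mathbb L}^1(\Pi)}\ll n^{-10}$ by \eqref{L1err}. This proves \eqref{weights}, and the theorem. $\square$

\begin{Remark}
Condition \eqref{H} holds for bounded sequences that are $\phi$-mixing at a geometric rate. The theorem also covers Bernoulli shifts. Let $(\omega_i)$ be iid with natural filtration $(\F_i)$, and let $Y_k=F((\omega_{k+i})_{i\in\mathbb Z})$ be bounded and centered. Assume that modifying the coordinates with $|i|\ge m$ changes $F$ by $O(\rho^m)$. Then $\chi_k=\sum_{j\le k}(Y_j-\E_k(Y_j))$ is bounded, and
$$X_k=Y_k-\chi_k+\chi_{k-1}=\E_k(Y_k)+\sum_{j<k}(\E_k-\E_{k-1})(Y_j)$$
is adapted. It changes by $O(m\rho^{m/2})$ when the $\omega_i$ with $i\le k-m$ are modified, so \eqref{H} holds. Taking binary digits, we obtain the rate $O(\log n)$ for H\"older observables of the doubling map, as conjectured in \cite{CDKM}.
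\end{Remark}

\subsection{Martingales with almost constant conditional variance}
Let $d_i=d_0\circ\tau^i$ be martingale differences with $\E(d_0^2)=1$. Let $M_n=d_1+\dots+d_n$ and $\delta_N=(\E_0(M_N^2))^{1/2}-\sqrt N$. The \emph{error} of an approximation $(W_k)_{k\le N}$ by a standard Gaussian random walk is $\max_{k\le N}|M_k-W_k|$. Let $e_r(N)$ be the infimum of the ${\mathbb L}^r$ norms of such errors. It is nondecreasing in $r$ and in $N$.

\begin{Proposition}\label{step}
For $r\ge2$, there are positive constants $c$ and $C$, depending only on $r$, with the following property. Let ${\mathcal E}$ be the error of an approximation up to time $N$. Let $a>0$, and let $K,L$ be integers such that $C(1+a^2)\le L\le K$. Then
\beq\label{stepineq}
e_r(KN)\le CLK^{1/r}\|{\mathcal E}\|_r+CK^2\Big(\|\delta_N\|_r+\|{\mathcal E}\one_{{\mathcal E}>a\sqrt N}\|_r+\sqrt Ne^{-cL/a^2}\Big)\,.
\eeq
\end{Proposition}

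\noindent{\bf Proof.} Divide time by $N$ and space by $\sqrt N$. All paths are now indexed by $N^{-1}{\mathbb N}$, and ${\mathcal E}$ and $\delta_N$ denote the rescaled quantities.

Concatenating $K$ shifted copies of the approximation gives a Brownian path $W$ on $[0,K]$. Let ${\mathcal E}_i$ be the error on the $i$-th block, and let $D_i$ be the increment of $M-W$ over this block. Let ${\mathcal H}_i$ be generated by $\F_{iN}$ and the first $i$ uniform variables. Put $\bar D_i=D_i\one_{|D_i|\le a}$.

The path $V^K(t)=W(t)+\sum_{i\le t}\bar D_i$ differs from $M$ by at most $\max_i{\mathcal E}_i+\sum_i|D_i-\bar D_i|$, which is allowed by \eqref{stepineq}. Let $V^i$ agree with $V^K$ on $[0,i]$, and continue as an independent Brownian path. We shall couple $V^i$ with $V^{i-1}$ conditionally on ${\mathcal H}_{i-1}$, for $i=K,\dots,1$. The last path $V^0$ is Brownian and independent of $\F_0$.

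\medskip

\emph{One block.} Move the origin of time to $i-1$, and write $D=\bar D_i$. In this part of the proof, expectations and norms are conditional on ${\mathcal H}_{i-1}$. We must couple $W+D\one_{[1,\infty[}$ with the Wiener measure $\Pi$, where $(D,W|_{[0,1]})$ is independent of the later increments of $W$. Set
$$\mu=|\E(D)|+L^{-1/2}\big|\E((W(1)+D)^2)-1\big|\,.$$
We have $\E(D_i)=0$ and $\|W(1)+D_i\|_2=1+\delta_N\circ\tau^{(i-1)N}$. Since $2+a\ll\sqrt L$, it follows that
\beq\label{mubound}
\mu\ll|\delta_N|\circ\tau^{(i-1)N}+\|D_i-\bar D_i\|_2\,.
\eeq

First spread the jump $D$ linearly over $[1,L]$. This moves the path by at most $|D|$, on $[0,L]$ only. The new law is $(1+\psi)\Pi$, where
$$1+\psi=\E\Big(\exp\Big(\frac{D\zeta}{\sqrt{L-1}}-\frac{D^2}{2(L-1)}\Big)\,\Big|\,W\Big),\qquad\zeta=\frac{W(L)-W(1)}{\sqrt{L-1}}\,.$$
As $\zeta$ is independent of $D$, we have $\|\psi\|_r\ll\|D\|_r/\sqrt L$.

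For $t\ge L$, let $\psi_t=\E(\psi\,|\,W(s),s\ge t)$, and let $\varphi_t$ be the ${\mathcal N}(0,t)$ density. Then $\psi_t$ is the value at $x=W(t)$ of
$$\E\big(G_x(W(1)+D)-G_x(W(1))\big),\qquad G_x(z)=\varphi_{t-1}(x-z)/\varphi_t(x)\,.$$
For $x=v\sqrt t$ and $j\le3$,
$$|G_x^{(j)}(z)|\ll t^{-j/2}\big(1+|v|+|z|/\sqrt t\big)^je^{2|vz|/\sqrt t}\,.$$
Expand $G_x$ to order two at $0$. The two remainders differ by at most
$$|D|\,(|W(1)|+a)^2\sup_{|z|\le|W(1)|+a}|G_x'''(z)|\,.$$
When $v$ is standard Gaussian, the ${\mathbb L}^r$ norm in $v$ of this supremum is $\ll t^{-3/2}\exp(C_r(|W(1)|+a)^2/t)$. Since $t\ge L\ge C(1+a^2)$, the Minkowski and Cauchy--Schwarz inequalities give
\beq\label{psit}
\sqrt t\,\|\psi_t\|_r\ll\mu+(L/t)\|D\|_r\,.
\eeq

On the event $\Gamma=\{a|\zeta|\le c_0\sqrt L\}$, we have $|\psi|\le1/10$ if $c_0$ is small and $C$ is large. Let $\tilde\psi=\psi\one_\Gamma-\E(\psi\one_\Gamma)$, and define $\tilde\psi_t$ from $\tilde\psi$ as above. Then $|\tilde\psi|\le1/5$ and $\|\psi-\tilde\psi\|_r\ll e^{-cL/a^2}$. By the Cauchy--Schwarz inequality, a maximal coupling of $(1+\psi)\Pi$ and $(1+\tilde\psi)\Pi$ moves the path on $[0,K]$ by $O(\sqrt Ke^{-cL/a^2})$ in ${\mathbb L}^r$, after decreasing $c$.

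Let $t^*$ be the number of the form $2^jL$ in $[K,2K[$. We now pass successively through the densities
$$1+\tilde\psi,\quad1+\tilde\psi_L,\quad1+\tilde\psi_{2L},\quad\dots,\quad1+\tilde\psi_{t^*},\quad1\,.$$
To reach $1+\tilde\psi_t$ from the preceding density, we apply Lemma \ref{OU} to the bridge on $[0,t]$, conditionally on $(W(s))_{s\ge t}$. The conditional density lies in $[1/2,3/2]$, as required. For the last move, we apply the lemma to the whole path on $[0,t^*]$.

By \eqref{psit}, for each $t\in\{L,2L,\dots,t^*\}$ we have made a bounded number of moves which affect $[0,K]$ only inside $[0,2t]$, and whose ${\mathbb L}^r$ norm is
$$\ll(L/t)\|D\|_r+\mu+\sqrt Ke^{-cL/a^2}\,.$$
The maximal coupling is counted with $t=t^*$.

\medskip

\emph{Summation.} We now integrate over ${\mathcal H}_{i-1}$. By \eqref{mubound}, the moves at scale $t$ have unconditional ${\mathbb L}^r$ norm $\ll(L/t)\|{\mathcal E}\|_r+u$, where
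$$u=\|\delta_N\|_r+\|{\mathcal E}\one_{{\mathcal E}>a}\|_r+\sqrt Ke^{-cL/a^2}\,.$$
Split the indices $i$ into $\lceil K/t\rceil$ groups of at most $t$ consecutive integers. At scale $t$, any given time is affected by at most four groups. So the supremum of the total displacement at this scale has ${\mathbb L}^r$ norm
$$\ll\lceil K/t\rceil^{1/r}\big(L\|{\mathcal E}\|_r+tu\big)\,.$$
Summing over $t$ gives the bound $LK^{1/r}\|{\mathcal E}\|_r+Ku$, up to a constant. This proves \eqref{stepineq}. $\square$

\begin{Theorem}\label{bounded}
Assume that $|d_0|\le\alpha$ and that $|\delta_N|\le\alpha$ for all $N$. Then, for all $r\ge2$ and $\kappa>0$, $e_r(n)\le C\alpha n^\kappa$, where $C$ depends only on $r$ and $\kappa$.
\end{Theorem}

\noindent{\bf Proof.} Note that $\alpha\ge1$. By Lemma \ref{energy}, an independent Gaussian walk gives $e_r(N)\ll\sqrt N+\alpha$. So we may assume that $n$ is large.

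Let $K=\lceil n^\kappa\rceil$, $x=\alpha K^2$ and $N_j=\lceil\alpha^2\rceil K^{4+j}$. We show by induction on $j$ that
\beq\label{ind}
e_r(N_j)\ll n^sx\qquad\text{for all }r\ge2\text{ and }s>0\,,
\eeq
with constants depending on $j$, $r$, $s$ and $\kappa$. The case $j=0$ follows from the bound above.

Assume \eqref{ind} for $j$, and fix $r$ and $s<\kappa/3$. For a large $r_1$, take an approximation up to time $N_j$ with $\|{\mathcal E}\|_{r_1}\ll n^{s/2}x$. Let $a=n^s$ and $L=\lceil n^{3s}\rceil$. Since $x\le\sqrt{N_j}$, we have, for $r_1$ large enough,
$$\|{\mathcal E}\one_{{\mathcal E}>a\sqrt{N_j}}\|_r\le\|{\mathcal E}\|_{r_1}\Big(\frac{\|{\mathcal E}\|_{r_1}}{n^sx}\Big)^{r_1/r-1}\ll\alpha\,.$$
Also $\sqrt{N_j}\,e^{-cL/a^2}\ll\alpha$. Proposition \ref{step} then gives $e_r(N_{j+1})\ll n^{4s}K^{1/r}x$. As $s$ is arbitrarily small, $r$ is arbitrarily large and $e_r$ increases with $r$, this proves \eqref{ind} for $j+1$.

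For $j=\lceil1/\kappa\rceil$ we have $N_j\ge n$, whence $e_r(n)\ll\alpha n^{3\kappa}$. Since $\kappa$ is arbitrary, the theorem follows. $\square$

\end{document}
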